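\documentclass[10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath}
\def\GL{{\rm GL}}\def\SO{{\rm SO}}\def\Ind{{\rm Ind}}\def\Aut{{\rm Aut}}
\def\Coh{{\rm Coh}}\def\sgn{{\rm sgn}}\def\diag{{\rm diag}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\e{\epsilon}\def\ab{|\cdot|}
\def\W{\mathcal W}\def\F{\mathcal F}\def\s{{}^\sigma\!}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Periods of critical values]{Eisenstein cohomology and the periods of critical values of Rankin--Selberg $L$-functions over totally real fields}
\author{Claude}
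\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach finitely many periods to each cohomological cuspidal representation of $\GL_n$ over a totally real field. We prove that the critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_{n'}$ are Galois-equivariant multiples of the monomials in these periods suggested by Deligne's conjecture. No regularity, self-duality or non-vanishing is assumed. Over $\Q$ all critical values are covered; over other fields one family of pairs of odd ranks is excluded. Rationality results for ratios of critical values and for character twists follow.\\
R\'esum\'e: Nous exprimons les valeurs critiques des fonctions $L$ de Rankin--Selberg sur un corps totalement r\'eel \`a l'aide de p\'eriodes attach\'ees \`a chacun des deux facteurs. Sur $\Q$ le r\'esultat est sans exception.
\end{abstract}

\maketitle

\section{The general setting}

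Let $F$ be a totally real field of degree $d$ and discriminant $D_F$, with ad\`ele ring $\A$ and standard additive character $\psi$. Fix a totally imaginary quadratic extension $F'$ of $F$. The letter $v$ denotes a real place, viewed as an embedding $F\to\C$, and $\p,\q$ denote finite places. Our $L$-functions have no archimedean factors, and induction is normalized.

The numbers considered below are attached to data on which $\Aut(\C)$ acts. For such a number $x$ and $\sigma\in\Aut(\C)$, let $x^\sigma$ be the number attached to the conjugate data. Put $\partial x=\sigma(x)/x^\sigma$. We write $x\sim y$ if $\sigma(x/y)=x^\sigma/y^\sigma$ for all $\sigma$.

Define $t_\sigma\in\hat\Z^\times$ by $\sigma(\psi(x))=\psi(t_\sigma x)$ on $\A_f$. For an algebraic Hecke character $\chi=\chi_0\ab^a$, with $\chi_0$ of finite order, put
$$\delta(\chi)=(2\pi i)^{da}\,\mathcal G(\chi_0).$$
Here $\mathcal G(\chi_0)$ is the Gauss sum of the restriction of $\chi_0$ to the id\`eles of $\Q$, so that $\partial\mathcal G(\chi_0)=\sigma(\chi_0(t_\sigma))$.

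Consider the spaces
$$\tilde S_n=\GL_n(F)\backslash\GL_n(\A)/\SO(n)^dK_f,\qquad S_n=\tilde S_n/\R_{>0},$$
and the Borel--Serre compactification $\bar S_n$, with boundary strata $\partial_P$. We pass to the limit over the level $K_f$ unless the contrary is stated. For an algebraic representation $E$ of ${\rm Res}_{F/\Q}\GL_n$ there is a $\sigma$-linear isomorphism $\sigma:H^\bullet(S_n,E)\to H^\bullet(S_n,\s E)$. It commutes with $\GL_n(\A_f)$ and with the group of components at infinity, whose characters are the \emph{signs} $\e\in\{\pm\}^d$. The cohomology is computed by automorphic forms and decomposes according to cuspidal support \cite{Fr,FS}. By \cite{JS}, the summands are distinguished by their unramified Hecke eigenvalues.

\section{The case of $\GL_n$: diagrams and periods}

Let $\Coh(n)$ be the set of cuspidal $\pi$ on $\GL_n(\A)$ such that $\pi\ab^{(1-n)/2}$ is cohomological. We recall the following from Clozel \cite{Cl}. The group $\Aut(\C)$ acts on $\Coh(n)$ through this twist, and $\pi$ has a number field $\Q(\pi)$ as field of rationality. There are an integer $w$, the \emph{weight}, and at each $v$ integers $a_1>\dots>a_n$ with $a_i+a_{n+1-i}=w$, such that the parameter of $\pi_v$ is the sum of
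$$\Ind_{\C^\times}^{W_\R}(z^{a_i}\bar z^{a_{n+1-i}}),\qquad 1\le i\le r(\pi):=\lfloor n/2\rfloor,$$
and, for odd $n$, of a character $t\mapsto t^{w/2}\e_v(t)$ with $\e_v\in\{1,\sgn\}=\{\pm\}$.

We call the intervals $[a_{n+1-i},a_i]$, $i\le r(\pi)$, the \emph{arcs} of $\pi$ at $v$. For odd $n$ we call $w/2$ its \emph{point}, and give it the sign $\e(\pi)=(\e_v)$. The arcs of $\s\pi$ at $\sigma v$ are those of $\pi$ at $v$, whereas $\e(\s\pi)=\e(\pi)$.

A \emph{diagram} consists of finitely many arcs with integer ends at each $v$, and finitely many signed integer points common to all $v$. These are its \emph{members}. Write $a\Subset b$ if $a$ lies in the interior of $b$. From now on a \emph{representation}, without qualification, is an isobaric sum of elements of the sets $\Coh(n)$, called its constituents. Its diagram is the union of theirs, $r(\cdot)$ is its number of arcs at one place, and $\omega_{(\cdot)}$ is its central character.

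\begin{defn}
A diagram is \emph{nested} if at each $v$ its arcs are totally ordered by $\Subset$ and contain its points in their interiors, and if it has either at most one point or two distinct points of opposite signs. A representation is \emph{nested} if its diagram is nested and no two constituents differ by a power of $\ab$. (The last condition only concerns characters.) It is \emph{pure} if, in addition, its constituents have the same weight. A pure diagram is a nested diagram with concentric members and equally many arcs at all places.
\end{defn}

Given a pure diagram, an arc $b$ at $v$ with ends in $\frac12+\Z$ \emph{lies in gap} $i=i(b)$ if it is interior to the $i$ largest arcs at $v$ and contains all other members in its interior.

\begin{defn}
A \emph{system of periods} for $\pi\in\Coh(n)$ consists of non-zero complex numbers $Q_{v,i}(\pi)$ and $c^\e(\pi)$. Here $(v,i)$ runs over the gaps in which an arc can lie, and $Q_{v,0}=1$. The sign $\e$ is arbitrary for even $n$, and is $\pm\e(\pi)$ for odd $n$. In these cases put $n_\e=n/2$ and $n_\e=(n\pm1)/2$, respectively.
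\end{defn}

These numbers are modelled on Yoshida's fundamental periods \cite{Yo}. Suppose that $\pi$ has a motive $M$ over $F$, with coefficients in a number field $E_0\subset\C$. Choose an $E_0\otimes F$-basis $e_1,\dots,e_n$ of $M_{\rm dR}$ such that, on each factor of $E_0\otimes F$, the steps of the Hodge filtration are spanned by the tails $e_k,\dots,e_n$. At each $v$ choose $E_0$-bases of the two eigenspaces of complex conjugation on the Betti realization. Let $B_v=(B_v^+\,|\,B_v^-)$ be the matrix whose columns are their coordinates. The \emph{motivic system} is
\begin{align*}
Q_{v,i}&=\text{the upper right $i\times i$ minor of }(B_v^+\,|\,{-B_v^-})B_v^{-1},\\
c^\e&=\prod_v\det(\text{first $n_\e$ rows of }B_v^{\e_v}).
\end{align*}
These are non-zero by the Hodge decomposition, and independent of the bases up to $\sim$. Also $\prod_v\det B_v\sim\delta(\omega_\pi)$; see \cite[\S\S6, 8]{De}. For an algebraic Hecke character $\chi$, the definitions give
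\begin{equation}\label{twist}
Q_{v,i}(\pi\chi)\sim\e_v(\chi)^i\,Q_{v,i}(\pi),\qquad c^{\e\e(\chi)}(\pi\chi)\sim\delta(\chi)^{n_\e}c^\e(\pi).
\end{equation}
We use motives only when $\pi$ is \emph{of CM type}, meaning that it is a character or an element of $\Coh(2)$ induced from $F'$. In that case $M$ exists as a motive for absolute Hodge cycles \cite{Sch}.

\section{The case of $\GL_n\times\GL_{n'}$ and Deligne's period}

Let $\pi\in\Coh(n)$ and $\pi'\in\Coh(n')$ have weights $w,w'$ and exponents $a_k,a'_l$. Abbreviate $L(\pi,\pi')=L(0,\pi\times\pi')$. The value at an integer $m$ is then $L(\pi,\pi'\ab^m)$. A star denotes the reflection $x\mapsto\frac12-x$ of a diagram.

The pair is \emph{critical} if $s=0$ is critical. By inspection of the $\Gamma$-factors, this means the following at each $v$. If $a$ is a member of $\pi$ and $b$ a member of $\pi'^*$, not both points, then $a\Subset b$ or $b\Subset a$. If both are points, then $\e_v(\pi)\e_v(\pi')$ is the sign of $a-b$. We use the same definition for arbitrary diagrams.

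For a critical pair, $\pi'$ is neither $\pi^\vee$ nor $\pi^\vee\ab$, so $L(\pi,\pi')$ is finite. By \cite{JS,Sh} and the functional equation,
\begin{equation}\label{noncentral}
L(\pi,\pi')\neq0\quad\text{unless the pair is \emph{central}, that is, }w+w'=1.
\end{equation}
Let $\nu=\nu(\pi,\pi')$ be the number of $(k,l)$ with $a_k+a'_l\ge1$. It equals $nn'/2$ or $(nn'\pm1)/2$, independently of $v$. Given systems of periods, put
\begin{equation}\label{Omega}
\begin{split}
P(\pi;\pi')&=\delta(\omega_\pi)^{r(\pi')}\,c^{\e(\pi')}(\pi)\prod_v\prod_{b}Q_{v,i(b)}(\pi),\\
\Omega(\pi,\pi')&=D_F^{\nu/2}\,P(\pi;\pi')\,P(\pi';\pi).
\end{split}
\end{equation}
Here $b$ runs over the arcs of $\pi'^*$ at $v$, and $i(b)$ is its gap with respect to $\pi$. Here and below, a factor involving the sign of a representation of even rank is omitted. Note that $P(\pi;\pi')$ depends on $\pi'$ only through its diagram. We extend $L$, $P$ and $\Omega$ multiplicatively to isobaric sums.

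\begin{prop}\label{CM}
If $(\pi,\pi')$ is a critical pair of CM type, then $L(\pi,\pi')\sim\Omega(\pi,\pi')$ for the motivic systems.
\end{prop}

\begin{proof}
The $L$-function is a product of Hecke $L$-functions of $F'$ or $F$. Deligne's conjecture is known for these, by Blasius \cite{Bl1} and by Siegel--Klingen \cite[\S6]{De}. It remains to compute Deligne's period, which we do as in \cite{Yo}. Up to $\sim$ it is $D_F^{\nu/2}\prod_v\Delta_v$. Here $\Delta_v$ is the minor of $B_v\otimes B_v'$ with rows $\lambda_v=\{(k,l):a_k+a'_l\ge1\}$, ordered lexicographically, and columns $B_v^+\otimes B_v'^+$ and $B_v^-\otimes B_v'^-$.

As a function of $B_v$, the minor $\Delta_v$ is semi-invariant under the lower triangular group on the left and the block diagonal group on the right. The $k$-th diagonal entry acts with exponent $\#\{l:(k,l)\in\lambda_v\}$. An arc of $\pi'^*$ in gap $i$ contributes $(2^i,1^{n-2i},0^i)$ to these exponents, and the determinant of each block on the right. This is the character of $Q_{v,i}\det B_v$. A point contributes the character of the $v$-factor of $c^{\e(\pi')}$. The same holds for $B'_v$. These groups have a dense orbit, so $\Delta_v$ is the $v$-factor of the expected monomial times a constant $\kappa_v\in\Q^\times$.

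The constant depends only on $\lambda_v$ and the signs of the points at $v$. Given $\lambda_v$, these signs are determined up to negating both conjugations. That operation permutes columns and multiplies the product of the $Q$'s by $(-1)^{r(\pi)r(\pi')}$, so it changes $\kappa_v$ by a sign independent of $\lambda_v$. Now $\sigma$ permutes the $\lambda_v$ and leaves the signs in place. Hence $\prod_v\kappa_v\sim1$.
\end{proof}

\section{The main result on critical $L$-values}

A critical pair of pure representations is \emph{exceptional} if both ranks are odd and each of the two has an arc of length $2$ at some place. Those places must be different. So no pair is exceptional if $F=\Q$, or if one of the two highest weights is parallel or regular. The $L$-function of an exceptional pair has just two critical points.

\begin{thm}\label{main}
One can choose a system of periods for every $n$ and every $\pi\in\Coh(n)$, satisfying \eqref{twist}, with the following property. For every critical pair $(\pi,\pi')\in\Coh(n)\times\Coh(n')$ that is not exceptional,
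$$\frac{L(0,\pi\times\pi')}{\Omega(\pi,\pi')}\in\Q(\pi)\Q(\pi'),$$
and for all $\sigma\in\Aut(\C)$
$$\sigma\left(\frac{L(0,\pi\times\pi')}{\Omega(\pi,\pi')}\right)=\frac{L(0,\s\pi\times\s\pi')}{\Omega(\s\pi,\s\pi')}.$$
\end{thm}

Thus one finite list of periods of $\pi$ serves for all $n'$, all $\pi'$ and all critical points. Central pairs are never exceptional, so \eqref{twist} gives at once:

\begin{cor}\label{ratios}
{\rm(i)} The vanishing of a central critical value $L(0,\pi\times\pi')$ is invariant under $\Aut(\C)$.

{\rm(ii)} Let $\chi$ be an algebraic Hecke character whose sign is the same sign $\eta$ at all places, for instance $\chi=\ab^m$ with $\eta=(-1)^m$. Suppose that $(\pi,\pi')$ and $(\pi,\pi'\chi)$ are critical and not exceptional, and that $L(\pi,\pi')\ne0$. With $\nu'=\nu(\pi,\pi'\chi)$,
$$\frac{L(0,\pi\times\pi'\chi)}{L(0,\pi\times\pi')}\sim D_F^{(\nu'-\nu)/2}\,\delta(\chi)^{\nu'}\,\frac{c^{\eta\e(\pi')}(\pi)}{c^{\e(\pi')}(\pi)}\,\frac{c^{\eta\e(\pi)}(\pi')}{c^{\e(\pi)}(\pi')}.$$
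\end{cor}

\begin{rem}
The case $\chi=\ab$, $nn'$ even, of (ii) is the theorem on successive critical values of Harder and Raghuram, announced in \cite{HR1} and proved in \cite{HR2}. Their relative period appears here as $c^\e/c^{-\e}$. For $\chi$ of finite order, (ii) is the kind of relation predicted by Blasius \cite{Bl2}. Clozel and Kret \cite{CK} proved (i) for self-dual representations under regularity conditions.

Individual values were treated for $n'=n-1$ and interlacing weights in \cite{Ma,Ra,LLS}. Formulas of the shape \eqref{Omega} for conjugate self-dual representations over CM fields, under further hypotheses, are the subject of \cite{Lin,GHL}. The closest result is Chen's cross-ratio formula \cite{Ch}, proved for $F=\Q$, $nn'$ even and sufficiently regular weights. Theorem~\ref{main} implies that formula for all pure representations over $\Q$. From Chen we take the idea of comparing representations with the same infinity type, so that archimedean constants cancel, and of ending the comparison with forms of CM type. The additional ingredients are Theorems~\ref{symbol} and~\ref{nonvan}.
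\end{rem}

\begin{rem}
We do not prove the formula for exceptional pairs. Nor do we identify the periods of a general $\pi$ with those of a motive, which is not known to exist.
\end{rem}

\section{Eisenstein cohomology and modular symbols}

Fix $\sigma$. Let $\Xi$ be nested of rank $n$. Let $I(\Xi)$ be the representation induced from its constituents in order of non-increasing weight, twisted by $\ab^{(1-n)/2}$. Let $E$ be the algebraic representation with the dual infinitesimal character, and put $b_n=\lfloor n^2/4\rfloor$.

At a finite place $I(\Xi)$ is isomorphic to a standard module. Indeed, two segments in the wrong order have exponents differing by less than $1$ \cite{JS}, so they are unlinked. Hence $I(\Xi)_f$ is isomorphic to its Whittaker model $\W(\Xi)$ \cite{JS2}.

At a real place, nested members induce irreducibly, by Speh's criterion. So $J_v:=I(\Xi)_v$ is irreducible if there is at most one point. If there are two, their characters induce to a representation of $\GL_2(\R)$ with a discrete series submodule and a finite-dimensional quotient. This submodule gives the irreducible generic submodule $J_v\subset I(\Xi)_v$.

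Let $\e$ be the sign of the largest point of $\Xi$, or any sign if there is no point. Fix a generator of the $\e_v$-part of $H^{b_n}(\mathfrak{gl}_n,\SO(n)\R_{>0};J_v\otimes E_v)$, with $J_v$ in its Whittaker model, depending only on $J_v$ and $\e_v$.

\begin{prop}\label{eis}
These generators and Eisenstein series define an isomorphism $\F$ from $\W(\Xi)$ onto the $\e$-part of the summand of $H^{db_n}(S_n,E)$ with the cuspidal support of $I(\Xi)$.
\end{prop}

\begin{proof}
For two different constituents $\rho_i,\rho_j$, in this order, the completed function $L(s,\rho_i\times\rho_j^\vee)$ is entire and non-zero at $s=1$. Normalized intertwining operators are holomorphic on the closed positive chamber \cite{MW1}. So the Eisenstein series is holomorphic at our point. Its Whittaker coefficient is the product of local Jacquet integrals divided by $\prod_{i<j}L^S(1,\rho_i\times\rho_j^\vee)$. This realizes $J_\infty\otimes\W(\Xi)$ in automorphic forms and defines $\F$.

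By \cite[Theorem 1.4]{FS}, the automorphic forms with this cuspidal support are spanned by derivatives of the Eisenstein series. The terms of the constant term belong to different cuspidal data. Hence this space is isomorphic to $\Ind(\otimes\rho_i\otimes{\rm Pol})\ab^{(1-n)/2}$, where ${\rm Pol}$ denotes the polynomials on $\mathfrak a_P^G$. Since ${\rm Pol}$ is $\mathfrak a_P^G$-acyclic, its cohomology in the lowest degree is that of $I(\Xi)$.

We compute the latter by \cite[III.3.3]{BW}. Suppose there are $r$ arcs and $p$ points. The length of the Kostant representative is the number of pairs of exponents $x>y$ with $x$ in an earlier block than $y$. This is $r(r-1)+rp$, plus $1$ if $p=2$. Adding $1$ for each arc, the lowest degree at $v$ is $b_n$. If $p=0$, both signs occur once in this degree. Otherwise the space is a line. Moving the character of the largest point to the first position and letting $\diag(-1,1,\dots,1)$ act shows that its sign is $\e_v$.

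Finally, if $p=2$, the same computation gives $\dim H^{b_n}(J_v)=2$ and $\dim H^{b_n-1}(I(\Xi)_v/J_v)=1$. So $H^{b_n}(J_v)$ maps onto that line.
\end{proof}

Put $\s W(g)=\sigma\big(W(\diag(t_\sigma^{1-n},\dots,t_\sigma^{-1},1)g)\big)$. This maps $\W(\Xi)$ to $\W(\s\Xi)$. By Proposition~\ref{eis} and uniqueness of Whittaker functionals, there is $u(\Xi,\e)\in\C^\times$ with
$$\sigma\F(W)=u(\Xi,\e)\,\F(\s W).$$
The next relation is a version of one found in \cite{Ma,GL,Ch}.

\begin{prop}\label{PR}
Let $X\boxplus A$ be nested, with $X$ pure of weight at least every weight of $A$. Then
$$u(X\boxplus A,\e)=\kappa\,u(X,\e)\,\partial L(1,X\times A^\vee),$$
where $\kappa$ depends on $X$ only through its diagram.
\end{prop}

\begin{proof}
Let $P$ be the maximal parabolic subgroup given by the two ranks. Then $I(X\boxplus A)$ is the unnormalized induction of $I(X)$ and an integral twist of $I(A)$. Realize both in their Whittaker models. For a finite-adelic section $f$, let $[f]$ be its Eisenstein class and put $\s f(g)=\s(f(g))$.

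Restrict $[f]$ to $\partial_P$, and project to the summand belonging to the cuspidal support of $X\otimes A$ on the Levi subgroup. Both maps commute with $\sigma$. Only the identity term of the constant term survives. The result is the image of $f$ under the map induced from $\F\otimes\F$, times a non-zero archimedean constant. Hence $\sigma[f]=\kappa_1u(X,\e)[\s f]$, with $\kappa_1$ of the required kind.

On the other hand $[f]=L^S(1,X\times A^\vee)^{-1}\F(W_f)$, where $W_f$ is the Jacquet integral of $f$ at the places of $S$ and is the normalized spherical vector elsewhere. The local Jacquet integrals are finite sums. Changing variables by $\diag(\dots,t_\sigma^{-1},1)$ gives $\s W_f=\kappa_2W_{\s f}$, where $\kappa_2$ involves only $\omega_A(t_\sigma)$ and the measures. The Euler factors at $S$ are finite at $1$ by \cite{JS} and commute with $\sigma$. The formula follows.
\end{proof}

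\begin{defn}
A critical pair $(X,Y)$ of nested diagrams is \emph{grounded} if $X\cup Y^*$ has exactly one point, or has three points of which the outer two come from the same side. In the second case we count the outer two as the ends of one arc. At each $v$ the members of $X\cup Y^*$ then form a chain under $\Subset$. The pair \emph{alternates} if consecutive members always come from opposite sides. Its \emph{sign} is that of the largest point of $X$ or of $Y$; when both exist, they agree by criticality.
\end{defn}

If two representations alternate, their ranks differ by one and their exponents interlace.

\begin{thm}\label{symbol}
Let $(\Sigma,\Pi)$ be an alternating pair of nested representations, of ranks $N+1$ and $N\geq1$ and of sign $\e$. Assume:
\begin{itemize}
\item[$(*)$] for each constituent $\rho$ of $\Sigma$ and each $e\in\{0,1\}$, there is a place $\p$ at which the cuspidal support of $\rho_\p$ is not contained in that of $\Pi_\p^\vee\ab^e$.
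\end{itemize}
Then, with $\kappa\in\C^\times$ depending only on $\sigma$ and the two diagrams,
$$\sigma(L(\Sigma,\Pi))=\kappa\,u(\Sigma,\e)\,u(\Pi,\e)\,\sigma(\omega_\Pi(t_\sigma))\,L(\s\Sigma,\s\Pi).$$
\end{thm}

For cuspidal $\Sigma$ this is the usual modular symbol argument. In general the period diverges; an analytic regularization is given in \cite{IY}. We regularize it by an operator defined algebraically.

\begin{proof}
Put $G=\GL_{N+1}\supset H=\GL_N$ and $\Pi^\flat=I(\Pi)|\det|^{N-1}$. Let $V_k$ be the span of $e_1,\dots,e_k$, and $P_k$ its stabilizer. Let $T_0$ be a finite set of places sufficient for $(*)$. Define
$$O_k^+=\{g:g_\p^{-1}V_k\subset V_N\ \text{for all }\p\in T_0\},\qquad O_k^-=\{g:e_{N+1}\in g_\p^{-1}V_k\ \text{for all }\p\in T_0\}.$$
For a proper standard parabolic subgroup $P$, let $O_P$ be the union of the $O_k^\pm$ with $P\subset P_k$. It equals $O^+_{k'}\cup O^-_{k''}$, where $k'$ is the least and $k''$ the greatest such $k$.

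\smallskip\noindent\emph{Step 1: an element of the Bernstein centre.}
By $(*)$, for each $\rho$ and each sign there is $\p\in T_0$ such that the cuspidal support of $(\Pi_\p^\flat)^\vee$ does not contain that of $\rho_\p\ab^{(-N\pm1)/2}$. The supports that do contain it form a Zariski closed set. Choose an element of the Bernstein centre of $H(F_\p)$ that vanishes on this set and equals $1$ on $(\Pi_\p^\flat)^\vee$. Let $z$ be the product of these elements.

Let $\mu$ be an irreducible representation of the Levi subgroup of $P$ which is a subquotient of one induced from the $\rho\ab^{-N/2}$ in some order. We claim that
\begin{equation}\label{kill}
zf\text{ vanishes on }O_P\quad\text{for all }f\in\Ind_P^G\mu .
\end{equation}
At $\p$, the condition defining $O_{k'}^+$ is $g_\p\in P_{k'}H$. Restriction to this set is an $H(F_\p)$-map to a representation induced from $P_{k'}\cap H$. Its factor $\GL_{k'}$ acts by the first block of $\mu$ twisted by $\ab^{1/2}$, the ratio of the normalizing characters. The support of that block contains the support of some $\rho\ab^{-N/2}$, so one factor of $z$ kills the restriction. For $O^-_{k''}$ use the last block and the twist $\ab^{-1/2}$. This proves \eqref{kill}. Applying $\sigma$ gives the same assertion for $\s z$ and $\s\Sigma$.

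\smallskip\noindent\emph{Step 2: a part of the boundary.}
Keep the level maximal outside a large finite set $S\supset T_0$. Let $Z\subset\bar S_{N+1}$ be the closed set whose intersection with each $\partial_P$ is the part lying over $O_P$. At finite level it is a union of components of closed faces of codimension one. Both $H(F_{T_0})$ and the spherical Hecke algebra $\mathbb T$ of $G$ outside $S$ act on $H^\bullet(Z,E)$. Let $\mathcal M$ be the set of operators $z^jt$ with $t\in\mathbb T$ acting by $1$ on $I(\Sigma)$. We claim that
\begin{equation}\label{killZ}
\text{every class in $H^\bullet(Z,E)$ is killed by an element of $\mathcal M$.}
\end{equation}
It suffices to prove this for each $H_c^\bullet(Z\cap\partial_P,E)$. The module $H_c^\bullet(\partial_P,E)$ is induced from $P$, and $H_c^\bullet(Z\cap\partial_P,E)$ consists of the restrictions of its sections to $O_P$. A given class lies in the induction of a module of finite length. By Kostant's theorem, Poincar\'e duality and \cite{Fr}, each irreducible subquotient $\mu$ of that module comes from an automorphic representation of the Levi subgroup. If $\mathbb T$ acts differently on $\Ind\,\mu$ and $I(\Sigma)$, some $t\in\mathcal M$ kills $\Ind\,\mu$. Otherwise \eqref{kill} applies, by \cite{JS}. This proves \eqref{killZ}.

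\smallskip\noindent\emph{Step 3: comparison with the integral.}
Work at a neat level. Let $y_k$ be a defining function of the face of type $P_k$. On a Siegel set it is comparable to the inverse of the $k$-th simple root. For small $c>0$, let $U_k$ be the union of those components of $\{y_k<c\}$ whose face lies over $O_k^\pm$. Then $U=\bigcup U_k$ is a neighbourhood of $Z$.

Let $h$ lie in a Siegel set of $H$. Insert the last entry of $\diag(h,1)$ among the diagonal entries according to size. The corresponding permutation matrix carries $\diag(h,1)$ into a Siegel set of $G$, and into $O_k^+\cup O_k^-$ for every $k$. The largest simple root is then at least a fixed positive power of $\|h\|$, up to a constant. So, outside a compact subset of $\tilde S_N$,
\begin{equation}\label{deep}
\diag(h,1)\in U_k\quad\text{and}\quad y_k\ll\|h\|^{-c'}\quad\text{for some }k,
\end{equation}
with $c'>0$ fixed. In particular, pull-back maps $H^\bullet(\bar S_{N+1},Z;E)$ to $H_c^\bullet(\tilde S_N,E)$.

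Let $\eta$ be the form representing $\F(W')$, $W'\in\W(\Pi)$, multiplied by the rational degree zero class $|\det|^{N-1}$. Interlacing gives a rational $H$-invariant pairing of the coefficient systems. Since $db_{N+1}+db_N=\dim\tilde S_N$, we get a number $\langle x,\eta\rangle$ for each $x\in H^{db_{N+1}}(\bar S_{N+1},Z;E)$. With rational Haar measures, this pairing is $H(F_{T_0})$-invariant and commutes with $\sigma$.

Take $W\in\W(\Sigma)$ and replace it by $z^jW$ with $j$ large. Let $\omega$ be the form representing $\F(W)$. By \eqref{kill}, the constant terms of its coefficients along $P_k$ vanish on $O_k^\pm$. By \cite[I.2.10]{MW2} there is $B$ such that, for a smooth metric on $\bar S_{N+1}$,
\begin{equation}\label{decay}
|\omega|\ll_A y_k^A(y_1\cdots y_N)^{-B}\quad\text{on }U_k,\text{ for all }A.
\end{equation}
Each derivative of $\omega$ satisfies a bound of the same kind.

Choose a smooth vector field $\xi$ on $\bar S_{N+1}$ with $\xi y_k=-y_k$ on $\{y_k<c\}$ for all $k$. Its flow $\phi_s$ preserves $U_k$ for $s\geq 0$ and has derivatives of at most exponential growth. Hence $\beta=-\int_0^\infty\phi_s^*\iota_\xi\omega\,ds$ is a primitive of $\omega$ on $U\cap S_{N+1}$ satisfying \eqref{decay}. The pair $(\omega,\beta)$ defines a relative class $x(\omega)$.

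By \eqref{deep}, both $\omega$ and $\beta$ decrease rapidly on $\tilde S_N$, while $\eta$ has moderate growth. Stokes' theorem gives the case $m=1$ of
\begin{equation}\label{stokes}
\langle m\,x(\omega),\eta\rangle=\int_{\tilde S_N}\omega\wedge\eta\qquad(m\in\mathcal M).
\end{equation}
The general case follows: $t\,x(\omega)$ is represented by $(\omega,t\beta)$, where $t\beta$ again satisfies \eqref{decay}, and $z$ does not change an invariant pairing with $\Pi^\flat$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $\omega'$ and $\eta'$ be the forms attached to $u(\Sigma,\e)\s W$ and $u(\Pi,\e)\s W'$. The relative classes $\sigma x(\omega)$ and $x(\omega')$ have the same image in absolute cohomology. By \eqref{killZ} they agree after applying some $\s m$. So \eqref{stokes} gives $\sigma(\int\omega\wedge\eta)=\int\omega'\wedge\eta'$.

The mirabolic subgroup lies in every $O_k^+$. The coefficients of $\omega$ are therefore cuspidal along it and have the usual Whittaker expansion on $H(\A)$. Inserting $|\det|^s$ gives an entire function of $s$, which unfolds for large ${\rm Re}\,s$. At $s=0$ we get
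$$\int\omega\wedge\eta=C_\infty\,L(\Sigma,\Pi)\,\Psi(W,W').$$
Here $\Psi$ is the product of the finite Rankin--Selberg integrals divided by their $L$-factors. It is a non-zero invariant pairing \cite[(9.4)]{JPSS}, unchanged by $z$. A change of variables in the local integrals gives
$$\Psi(\s W,\s W')=\sigma\big(\omega_\Pi(t_\sigma)\Psi(W,W')\big).$$
The constant $C_\infty$ is the archimedean modular symbol of the $J_v$, times $\Gamma$-factors that are finite by criticality. It is non-zero by Jin--Liu--Sun \cite[Theorem 1.6(b)]{JLS}, who prove non-vanishing for all generic cohomological representations with interlacing weights and matching signs. The signs match because $|\det|^{N-1}$ and the orientation both contribute $\sgn^{N-1}$. Choosing $\Psi(W,W')\ne0$ finishes the proof.
\end{proof}

\section{Auxiliary representations with non-zero central values}

Let $T$ be a finite non-empty set of finite places prime to $2D_{F'}$. For each $\p\in T$ fix a character $\theta_\p$ of $\mathcal O_\p^\times$ with $\theta_\p^2\ne1$. A representation is \emph{auxiliary} if its cuspidal support at each $\p\in T$ consists of characters that restrict to $\theta_\p$. There are auxiliary characters of finite order of every sign. Twisting by them, we get auxiliary representations of CM type and rank two with any pure diagram of that rank.

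\begin{thm}\label{nonvan}
For each $k$ there is $C$ with the following property. Let $\pi_1,\dots,\pi_l$ be cuspidal representations of total rank at most $k$. Consider a pure diagram with either $2k$ arcs at each place and no point, or $k$ arcs and a point. Suppose that the ratios of consecutive radii at each place are at least $C$, and in the second case that all radii are at least $C$. Then this is the diagram of an auxiliary $A$ with $L(\pi_j,A)\neq0$ whenever $(\pi_j,A)$ is critical.
\end{thm}

Note that the innermost arcs are unrestricted in the first case. We use Poincar\'e series built from very regular discrete series; compare \cite{KLS} and, for a related approach to non-vanishing, \cite{Pr}.

\begin{proof}
In the first case put $F_1=F'$ and $G={\rm U}(k,k)$. In the second put $F_1=F$ and $G={\rm Sp}_{2k}$. Let $w$ be the weight of the diagram. We shall take
$$A={\rm AI}_{F'}^F(\Sigma\otimes\eta)\otimes\chi,\qquad\text{respectively}\qquad A=\Sigma\otimes\chi\ab^{w/2}.$$
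Here $\Sigma$ is the transfer \cite{CKPS,KK} of a generic cuspidal representation $\varsigma$ of $G(\A)$, unramified at $T$, whose archimedean component is a generic discrete series $\mathcal D$. The character $\eta$ is unramified above $T$ and has type $z^{1/2}\bar z^{w-1/2}$. The character $\chi$ is auxiliary of finite order, with the sign required by the point. We also make $\chi^2$ ramified at a further place where everything else is unramified. The Harish-Chandra parameter of $\mathcal D_v$ is the list of radii, shifted by $(w-1)/2$ in the unitary case. Then $A$ is auxiliary and has the given diagram.

Let $\tau=\boxplus\tau_i$ be a sum of distinct unitary cuspidal representations over $F_1$, of total rank $k$. We include the unitary twists of the constituents of all $(\pi_j\chi)_{F'}\otimes\eta$, respectively $\pi_j\chi$, and fill up with characters. By the choice of $\chi$ we may assume that no $\tau_i$ is the conjugate dual of any $\tau_j$. By \eqref{noncentral} it suffices to achieve $L(\frac12,\Sigma\times\tau)\ne0$.

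\smallskip\noindent\emph{Step 1: the integral.}
Let $\GL_k(F_1)\ltimes V$ be the Siegel parabolic subgroup, where $V$ consists of hermitian matrices $b$. Let $N=N_kV$ be the maximal unipotent subgroup. Its generic character $\psi_N$ is $\psi(b_{kk})$ on $V$. Let $\omega$ be the Weil representation on Schwartz functions $\Phi$ on $\A_{F_1}^k$, in which $b$ acts by $\psi(-xb\,{}^t\bar x)$, and let $\Theta_\Phi$ be the theta series.

Realize $\tau$ by Eisenstein series. Let $\mathcal E(f,s)$ be the Siegel Eisenstein series induced from $\tau|\det|^s$, twisted by the inverse of the character through which $\GL_k$ acts in $\omega$, apart from $|\det|^{1/2}$. In the symplectic case $\Theta_\Phi$ and $\mathcal E$ live on the double cover, and their product descends. The point $s=0$ is on the unitary axis, so $\mathcal E$ is holomorphic there. With $e=(0,\dots,0,1)$, a cusp form $\varphi\in\varsigma$ satisfies
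\begin{align*}
\int_{G(F)\backslash G(\A)}\varphi\,\Theta_\Phi\,\mathcal E(f,s)&=\int_{N(\A)\backslash G(\A)}W_\varphi(g)\,\omega(g)\Phi(e)\,f_s^\psi(g)\,dg\\
&=\frac{L^S(s+\frac12,\Sigma\times\tau)}{L^S(2s+1,\tau,R)}\,Z_S(s);
\end{align*}
see \cite{GPR} and \cite[Chapter 3]{GRS}. Here $f^\psi$ is the Whittaker coefficient along $N_k$, $R$ is an Asai representation or ${\rm Sym}^2$, and $Z_S$ is the integral over the places in $S$. The unfolding uses only the cuspidality of $\varphi$. In particular the integral vanishes unless $\varsigma$ is generic.

If $\varsigma$ is generic and $\varsigma_\infty=\mathcal D$, the constituents of $\Sigma$ are (conjugate) self-dual and regular algebraic up to twist. They are tempered everywhere by \cite{Ca}, after a quadratic base change if necessary. So $\varsigma$ is tempered \cite{CKPS,KK}, and $Z_S$ converges at $s=0$. The denominator has no zero there \cite{Sh}. It therefore suffices to find a cusp form of type $\mathcal D$, spherical at $T$, which pairs non-trivially with some $\Theta_\Phi\,\mathcal E(f,0)$.

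\smallskip\noindent\emph{Step 2: Poincar\'e series.}
The normalized exponents of the Jacquet module of $\mathcal D_v$ are restrictions of Weyl conjugates of its parameter. Their coefficients on the simple roots are signed sums of radii, or halves of such sums. In the unitary case each sum has equally many terms of either sign, so it involves at least two radii. The coefficients are positive by square integrability. By our hypothesis they therefore tend to infinity with $C$.

By \cite[\S15.2]{Wa2}, a $K$-finite Whittaker function $\Lambda_\infty$ of $\mathcal D$ then satisfies $|\Lambda_\infty(uak)|\ll\|a\|^{-M}$, where $M$ is as large as we wish. In contrast, $\sum_x|\omega(g)\Phi(x)|$ and $\mathcal E(f,0)$ have exponents of growth bounded in terms of $G$ alone \cite[I.4.1]{MW2}.

Let $\Lambda=\Lambda_\infty\prod\Lambda_\p$. Each $\Lambda_\p$ is to be smooth, left $\psi_N$-equivariant and compactly supported modulo $N$. At almost all places, including those of $T$, it is the spherical function supported on $NG(\mathcal O_\p)$. Put
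$$\varphi(g)=\sum_{\gamma\in N(F)\backslash G(F)}\Lambda(\gamma g).$$
This series and its derivatives are dominated by $\sum_{\gamma\in G(F)}\|\gamma g\|^{-M}$. Choose $C$ so large that this majorant is bounded and integrable against functions of the growth just described. Then $\varphi$ is a square integrable automorphic form of type $\mathcal D$. It is cuspidal by \cite{Wa1}.

\smallskip\noindent\emph{Step 3: isolating one term.}
Let $\q\notin T$ be a place where all data are unramified. Take for $\Phi_\q$ the characteristic function of $e+\q^m\mathcal O_{F_1,\q}^k$, and for $\Lambda_\q$ a function supported sufficiently near $N$. After unfolding $\varphi$, the pairing is a non-zero multiple of
$$\int_{N(\A^\q)\backslash G(\A^\q)}\Lambda^\q(g)\int_{N(F)\backslash N(\A)}\psi_N(u)\sum_{x\in F_1^k}\omega(ug)\Phi(x)\,\mathcal E(ug;f,0)\,du\,dg.$$
Use a fundamental domain with $u_\q\in N(\mathcal O_\q)$. Then $m$ enters only through the factor $\Phi_\q(x)$. By dominated convergence, the expression tends as $m\to\infty$ to its term $x=e$.

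In that term, integration over $V$ replaces $\mathcal E$ by its constant term $\sum_If_I$. Here $I$ runs over subsets of the constituents of $\tau$, and $f_\emptyset=f$. The section $f_I$ is induced from the representation $\tau_I$ obtained by replacing the $\tau_i$, $i\in I$, by their conjugate duals. So the limit is
$$\sum_I\int_{N(\A^\q)\backslash G(\A^\q)}\Lambda^\q(g)\,\omega(g)\Phi(e)\,f_I^\psi(g)\,dg.$$
For each $I\neq\emptyset$, choose a new unramified place $\p$ where $\tau_I$ and $\tau$ differ. Their spherical Whittaker functions are not proportional on integral matrices. So some spherical $\Lambda_\p$ kills the term $I$ and does not kill the local factor of the term $\emptyset$.

\smallskip\noindent\emph{Step 4: the remaining local factors.}
At each remaining bad place, finite or real, take $\Lambda$ with $\Lambda(1)\ne0$. The local integral for $I=\emptyset$ converges absolutely and is continuous in the data. At infinity this holds because $\mathcal D$ and $\tau_\infty$ are tempered.

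Concentrate $f$ near the identity in the big cell, and concentrate $\Phi$ near $e$. This reduces non-vanishing to that of an integral of $\Lambda W_\tau$ times a power of $|\det|$ over the mirabolic subgroup of $\GL_k$, modulo $N_k$. The Kirillov model of $\tau$ contains all smooth functions of compact support modulo $N_k$, by Gelfand--Kazhdan and \cite{Ja}. So this integral can be made non-zero. By continuity, $f$ and $\Phi$ can then be taken $K$-finite. The limit in Step 3 is now non-zero, and hence so is the pairing for large $m$.
\end{proof}

Let $\mathcal C$ be a finite set of finite order characters that contains an auxiliary character of each sign. We call $(T,\theta,\mathcal C)$ a \emph{frame}. A \emph{model} is a pure auxiliary representation with constituents of CM type, such that $L(\rho,\chi\ab^m)\ne0$ for each constituent $\rho$ of rank two and each $\chi\in\mathcal C$, whenever this value is critical.

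\begin{lemma}\label{models}
Given finitely many models $\tau_j$, every pure diagram is that of a model $\tau$ with $L(\tau_j,\tau)\neq0$ whenever the pair is critical.
\end{lemma}

\begin{proof}
Realize the point by a character in $\mathcal C\ab^\Z$ and the arcs by auxiliary representations induced from $F'$. We may twist each inducing character by a character $\xi$ of finite order, unramified above $T$. By \eqref{noncentral}, it suffices to make finitely many central critical Hecke $L$-values $L(0,\lambda_i\xi)$ of $F'$ non-zero.

Let $p$ be a large prime that splits completely in $F'$. Then every CM type is $p$-ordinary. Let $\Gamma$ be the Galois group of the composite of the $\Z_p$-extensions of $F'$. The Katz measure \cite{Ka,HT} gives, for each $i$, an element of the Iwasawa algebra of $\Gamma$ whose value at $\xi$ is a multiple of $L(0,\lambda_i\xi)$. It is non-zero, since it also interpolates absolutely convergent Euler products. The product of these elements is a non-zero power series, so it is non-zero at some $\xi$ of finite order.
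\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix a frame and $\sigma$. A representation is \emph{admissible} if all its constituents are auxiliary, except at most one, which is unramified at $T$. Two admissible representations are \emph{separated} unless they have unramified constituents $\rho,\rho'$ with $\rho_\p\cong\rho'^\vee_\p\ab^e$ for some $e\in\{0,1\}$ and all $\p\in T$. By strong multiplicity one, each critical cuspidal pair is unramified and separated for a suitable frame.

A critical pair of nested diagrams is \emph{roomy} if it becomes grounded after adding at most one point. We record when this happens for pure diagrams.
\begin{itemize}
\item If exactly one rank is odd, the pair is already grounded.
\item If both are even, it is roomy when some element of $\frac12\Z$ is interior to all arcs. In particular, central pairs are roomy.
\item If both are odd, the two points are at distance $\Delta=|w+w'-1|/2$. One can add a third at distance $\frac12$ beyond one of them, unless both diagrams have an arc of radius $\Delta+\frac12$. So a pair that is neither roomy nor exceptional has $\Delta\ge\frac32$.
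\end{itemize}
A grounded pair can be made to alternate: between two consecutive members from the same side, insert the smaller one widened by $\frac12$ at each end.

An arc is in \emph{slot} $j$ if its ends are within $10^{j-1}$ of $\pm10^j$. By \emph{remote} arcs we mean arcs which at each place occupy distinct slots $j$, so large that the other members under discussion lie in $[-10^{j-1},10^{j-1}]$.

\begin{lemma}\label{fill}
Let $X_\alpha$ and $Y_\beta$ be finitely many nested representations, of ranks independent of $\alpha$ and $\beta$. Let $\mathfrak a,\mathfrak b$ be diagrams, with at most one point between them, such that all $(X_\alpha\cup\mathfrak a,Y_\beta\cup\mathfrak b)$ alternate. Then there are auxiliary $A$ and $B$, whose diagrams are $\mathfrak a$ and $\mathfrak b$ together with remote arcs, such that all $(X_\alpha\boxplus A,Y_\beta\boxplus B)$ are alternating pairs of nested representations and
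$$L(X_\alpha,B)\,L(A,Y_\beta)\,L(A,B)\ne0.$$
We may prescribe which side has the larger rank.
\end{lemma}

\begin{proof}
Enlarge $T$ by a place $\q$ where all $X_\alpha,Y_\beta$ are unramified. This keeps a new character from being a twist of an old one. Each member of $\mathfrak b$, and then each member of $\mathfrak a$, will be realized by its own representation from Theorem~\ref{nonvan}, with all other arcs remote. Fix their ranks in this order, large enough for the required non-vanishing.

Add representations of rank two to one side until the total ranks differ by one in the prescribed direction. Give them a weight for which \eqref{noncentral} applies. At each $v$ the given chain alternates, so its two sides have numbers of exponents differing by one. Hence the remaining arcs can be ordered so as to continue the alternation. Put them, in this order, in sufficiently sparse slots and apply Theorem~\ref{nonvan}.
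\end{proof}

The constituents of $A$ and $B$ satisfy the requirement in $(*)$ at $\q$, because $\theta_\q\ne1,\theta_\q^{-1}$. If $X_\alpha$ and $Y_\beta$ are admissible and separated, all of $(*)$ holds once we put an unramified constituent of largest rank on the larger side. We always do so. We can also ensure $N\ge1$ by adding an outer arc to each side.

Apply this and Theorem~\ref{symbol} to a central cuspidal pair, in a suitable frame. It follows that
\begin{equation}\label{vanish}
L(\pi,\pi')\neq0\iff L(\s\pi,\s\pi')\ne0
\end{equation}
for every critical pair. So $\partial$ is defined on all non-zero critical values.

\begin{prop}\label{key}
Let $X_1$ be admissible and $X_2$ auxiliary, both pure with the same diagram $X$. Let $\mathcal Y$ be the set of admissible cuspidal $Y$ such that $(X_1,Y)$ is critical, separated and not exceptional, and $L(X_1,Y)L(X_2,Y)\ne0$. Put
$$\phi(Y)=\partial\big(L(X_1,Y)/L(X_2,Y)\big),\qquad\gamma=\sigma\big((\omega_{X_1}/\omega_{X_2})(t_\sigma)\big).$$
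There are constants $q_{v,i}$ and $c^\e$, with $q_{v,0}=1$, such that for all $Y\in\mathcal Y$
\begin{equation}\label{shape}
\phi(Y)=\gamma^{r(Y)}\,c^{\e(Y)}\prod_v\prod_{b\text{ arc of }Y^*}q_{v,i(b)}.
\end{equation}
\end{prop}

\begin{proof}
Extend $\phi$ multiplicatively. Suppose Theorem~\ref{symbol} applies to $X_\alpha\boxplus A$ and $\Pi$ for $\alpha=1,2$, with non-zero $L$-values. Put $U(A)=u(X_1\boxplus A,\e)/u(X_2\boxplus A,\e)$. Dividing the two identities gives
\begin{equation}\label{U}
\phi(\Pi)=\begin{cases}U(A)&\text{if $\Pi$ has the smaller rank,}\\ \gamma\,U(A)&\text{if $\Pi$ has the larger rank.}\end{cases}
\end{equation}

\noindent\emph{Step 1: exchange.}
Let $Y_1$ be admissible and $Y_2$ auxiliary, both nested, of the same rank, with constituents in $\mathcal Y$ and at most one point. Suppose that:
\begin{itemize}
\item adding one and the same point, or none, grounds both $(X,Y_1)$ and $(X,Y_2)$, with the same sign;
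\item at each $v$, the $j$-th largest arcs of $Y_1^*$ and $Y_2^*$ lie in the same gap, and each contains the $(j+1)$-st members of both in its interior.
\end{itemize}
Then the same insertions make both pairs alternate, if we widen the convex hull of the two corresponding members. Lemma~\ref{fill} and \eqref{U} give $\phi(Y_1\boxplus B)=\phi(Y_2\boxplus B)$. Hence $\phi(Y_1)=\phi(Y_2)$.

\smallskip\noindent\emph{Step 2: the outer gap.}
Call $g$ a \emph{filler} if it is auxiliary and cuspidal of rank two, the arcs of $g^*$ lie in gap $0$, and $(X,g)$ is not central. By Step 1, $\phi$ is constant on fillers. Complete the roomy pair $(X,\emptyset)$ by Lemma~\ref{fill}, with $B$ on the smaller side. Add to $B$ a filler $g$ whose arcs lie outside all others, and whose weight is not central for any constituent of $A$. The two cases of \eqref{U} give $\phi(g)=\gamma$.

Put $\phi^0(Y)=\phi(Y)\gamma^{-r(Y)}$. If two diagrams consist of \emph{cores} satisfying the two conditions of Step 1, with equally many arcs at each place, together with remote arcs, then the values of $\phi^0$ agree. Indeed, adding fillers makes the ranks equal and makes the occupied slots the same at every place.

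\smallskip\noindent\emph{Step 3: roomy pairs.}
Let $b$ be a single arc at one place, or a signed point, which forms a roomy pair with $X$. A \emph{probe} for $b$ is a pure auxiliary representation, with constituents in $\mathcal Y$, whose reflected diagram consists of $b$ and remote arcs. Probes exist by Theorem~\ref{nonvan}. By Step 2, their value of $\phi^0$ depends only on $b$.

This value is unchanged if an arc is enlarged within its gap, or if a point is moved keeping its sign. Any two arcs in one gap lie in a third. So the value is a constant $q_{v,i}$ or $c^\e$. In gap $0$ we can make $b$ remote and compare with the empty representation, so $q_{v,0}=1$.

Now let $(X,Y)$ be roomy. Each member of $Y^*$ has a probe. Choose them in disjoint slots and compare $Y$ with their sum by Step 2. This gives \eqref{shape}. For $F=\Q$ all pairs are roomy, and the proof is complete.

\smallskip\noindent\emph{Step 4: to the right of the centre.}
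Let $X,Y$ have ranks of equal parity and weights with $w+w'\ge2$. If the ranks are odd, we may assume $\Delta\ge\frac32$. If they are even, we use \cite[Theorem 7.21]{HR2}: for cuspidal representations of even ranks, the ratio of successive critical values of the completed $L$-function is $\Aut(\C)$-equivariant. It gives $\phi(Y)=\phi(Y\ab^{-1})$ when $w+w'\geq4$, so we may assume $w+w'\in\{2,3\}$. Separation is not used in this step.

The diagram of $Y^\vee\ab$ is $Y^*$ moved by $\frac12$ towards the centre of $X$. Hence $X_\alpha\boxplus Y^\vee\ab$ is nested, and $X_\alpha$ has the largest weight. Some element of $\frac12+\Z$ is interior to all its arcs, and lies between its points if it has any. In the even case this is because the two centres differ by at most $\frac12$.

Put a point there on the opposite side, and one arc just outside each arc of the resulting chain. Apply Lemma~\ref{fill} with $\mathfrak a$ empty and $B$ on the larger side. The representations added to $X_\alpha\boxplus Y^\vee\ab$ have rank two. We may take them to be of very negative weight, unramified at $\q$, and of the form $g^\vee\ab$ for fillers $g$. Thus $X_\alpha\boxplus A$ alternates with $B$, where $A^\vee\ab$ is the sum of $Y$ and fillers. Condition $(*)$ holds at $\q$. By \eqref{U} and Proposition~\ref{PR},
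$$\phi(B)=\gamma\,U(A)=\gamma^{1+r(A)}\,U(\emptyset)\,\phi^0(Y).$$
Step 3 applies to the constituents of $B$. Now $B^*$ has one arc for each arc of $A$, in the same gap, and its other members lie in gaps that do not depend on $Y$. Keeping the sign of the point fixed, we conclude that $\phi^0(Y)/\prod q_{v,i(b)}$ does not depend on $Y$. To evaluate it, run the same argument with $Y$ empty in the even case, and with $Y$ an auxiliary character in the odd case. We find $1$ and $c^{\e(Y)}$, respectively.

\smallskip\noindent\emph{Step 5: to the left of the centre.}
Let $\phi^\vee$ be attached to $X_1^\vee,X_2^\vee$ and the characters $\theta_\p^{-1}$. The local Langlands correspondence commutes with $\sigma$ in our normalization \cite{He}, and $\sigma\psi=\psi(t_\sigma\,\cdot)$. So the quotient of the finite $\varepsilon$-factors of $X_1\times Y$ and $X_2\times Y$ has $\partial$ equal to $\gamma^{{\rm rank}\,Y}$. The functional equation gives
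$$\phi(Y)=\gamma^{{\rm rank}\,Y}\phi^\vee(Y^\vee\ab).$$
Steps 3 and 4 for $\phi^\vee$ now give a formula of the shape \eqref{shape}, valid when $w+w'\le0$ and also for roomy pairs. Evaluating on probes shows that its constants are those of Step 3.
\end{proof}

\subsection*{Definition of the periods}
Give models their motivic periods. If $X_1$ and $X_2$ in Proposition~\ref{key} are both models, then
\begin{equation}\label{transfer}
L(X_1,Y)/L(X_2,Y)\sim P(X_1;Y)/P(X_2;Y)\qquad(Y\in\mathcal Y).
\end{equation}
Indeed, by \eqref{shape} and Lemma~\ref{models} we may replace $Y$ by a model, and then Proposition~\ref{CM} applies.

Let $\rho$ be cuspidal and admissible, and choose a model $\tau$ with the same diagram. By Theorem~\ref{nonvan}, choose a pure auxiliary $A$ with $L(\rho,A)L(\tau,A)\neq0$ whose reflected diagram consists of arcs in gap $0$ and one further member. That member is an arc at $v$ in gap $i$, or a point of sign $\e$. Define $Q_{v,i}(\rho)$, respectively $c^\e(\rho)$, by
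\begin{equation}\label{define}
P(\rho;A)=P(\tau;A)\,L(\rho,A)/L(\tau,A).
\end{equation}
The value of $\partial$ on this period is independent of $A$ by \eqref{shape}. It is independent of $\tau$ by \eqref{transfer}, applied to one $A$ suitable for two given models. If $\rho$ is a constituent of a model we may take $\tau=\rho$, and we recover its motivic periods.

With these periods, \eqref{transfer} holds for all $X_1,X_2$ as in Proposition~\ref{key}. To see this, note that $\partial$ of either side has the shape \eqref{shape}, so it suffices to test on probes. Choose models of all constituents of $X_1$ and $X_2$, and probes whose $L$-values with these models are also non-zero. By \eqref{shape} and \eqref{define} we may replace each constituent by its model. This reduces us to the case already treated.

Next we remove the choices. Let $\pi\in\Coh(n)$, and consider the frames for which $\pi$ is unramified at $T$. Choices valid for a frame are valid for any smaller one, and frames with disjoint sets $T$ lie in a common frame. Comparing two frames with a third disjoint from both, we see that $\partial$ of the period does not depend on the frame.

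Denote this value by $z_\sigma(x)$, where $x=(\pi,v,i)$ or $(\pi,\e)$. It satisfies $z_{\sigma\sigma'}(x)=\sigma(z_{\sigma'}(x))\,z_\sigma({}^{\sigma'}\!x)$. Restrict it to the stabilizer of $x$ and divide by the coboundary of one number \eqref{define}. The result is trivial on the stabilizer of the data defining that number, which is $\Aut(\C/E_0)$ for a number field $E_0$. By Hilbert's Theorem 90 it is a coboundary. We can therefore choose a number $p(x)\neq0$ for one $x$ in each orbit so that $p(\s x)=\sigma(p(x))/z_\sigma(x)$ is well defined. These numbers are the periods of Theorem~\ref{main}. They agree with \eqref{define} up to $\sim$ in every frame.

If $\chi=\chi_0\ab^a$ is unramified at $T$, then $(\tau\chi,A\chi^{-1})$ is a valid choice for $\pi\chi$, with $\mathcal C\chi_0^{-1}$ in place of $\mathcal C$. The $L$-values in \eqref{define} do not change. So \eqref{twist} for $\pi$ follows from \eqref{twist} for the constituents of $\tau$.

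\subsection*{End of the proof}
Put $R=L/\Omega$. Since $P(Y;X)$ depends only on the diagram of $X$, \eqref{transfer} says that
\begin{equation}\label{R}
R(X_1,Y)\sim R(X_2,Y).
\end{equation}
Let $(\pi,\pi')$ be critical and not exceptional. By \eqref{vanish} we may assume $L(\pi,\pi')\neq0$. Choose a frame for which the pair is unramified and separated, and a model $\tau'$ with the diagram of $\pi'$.

Let $X$ be either $\pi$ or a pure auxiliary representation forming a non-exceptional critical pair with $\pi'$. Suppose that $L(X,\pi')L(X,\tau')\ne0$. By Lemma~\ref{models}, choose a model $\tau$ with the diagram of $X$ and $L(\tau,\tau')\neq0$. Applying \eqref{R} once in each variable, and then Proposition~\ref{CM}, gives
\begin{equation}\label{chain}
R(X,\pi')\sim R(X,\tau')\sim R(\tau,\tau')\sim1.
\end{equation}
If $(\pi,\pi')$ is not central, we may take $X=\pi$ by \eqref{noncentral}, and we are done.

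Suppose it is central. By symmetry assume that $w$ is even; then $n'$ is even. Put $r=r(\pi)$ and $k=2n'$. Theorem~\ref{nonvan} gives the following auxiliary representations of weight $w$, all with non-zero $L$-values against $\pi'$ and $\tau'$.
\begin{itemize}
\item For $1\le j\le r$, a representation $A_j$ with the $j$-th arc of $\pi$ and $2k-1$ remote arcs at each place.
\item A representation $A_0$ with a point, of sign $\e(\pi)$ if $n$ is odd, and $k'$ remote arcs. Here $k'\in\{2k,2k+1\}$ is chosen so that $r(2k-1)+k'$ is even.
\item A representation $B$ having all these $r(2k-1)+k'$ remote arcs, and also the point of $A_0$ if $n$ is even.
\end{itemize}
The remote arcs are placed in distinct, sufficiently sparse slots. Then $\pi\boxplus B$ and $A=A_0\boxplus\dots\boxplus A_r$ are pure with the same diagram. By \eqref{R},
$$R(\pi,\pi')\,R(B,\pi')\sim R(A,\pi').$$
By \eqref{chain}, both $R(B,\pi')$ and $R(A,\pi')$ are $\sim1$. Hence $R(\pi,\pi')\sim1$, which is the asserted equivariance. Taking $\sigma$ trivial on $\Q(\pi)\Q(\pi')$ gives the rationality. \qed

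\end{document}
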